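# Unit-area triangles and point-cylinder incidences in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $n$ points in $\mathbb R^3$ span $O(n^{7/3})$ triangles of unit area. The problem goes back to Erdős and Purdy, who proved the bound $O(n^{8/3})$ in 1971. The best previous exponent was $17/7$, due to Dumitrescu, Sharir and Tóth.

The main step is an incidence theorem. For any $m$ points in space, only $O(m^2)$ circular cylinders contain at least $Cm^{1/3}$ of them on distinct rulings, where $C$ is an absolute constant.

To prove it, we lift the cylinders to curves in the five-dimensional space of line-plane flags, reduce modulo a large prime, and use Fermat quotients to attach two more coordinates to each flag. The polynomial method is then applied in dimension seven.

## 1 Introduction

**Overview.** This paper concerns the largest number of triangles of the same positive area that $n$ points in three dimensions can span. Once two vertices are fixed, the third lies on a circular cylinder, so this is an incidence problem for $n$ points and about $n^2$ cylinders. We prove a new bound for such incidences (Section 3) and deduce that there are $O(n^{7/3})$ triangles (Section 2). We first review the problem and the tools that we need.

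**Triangles of equal area.** Erdős and Purdy [11] showed that a section of the planar lattice spans $\Omega(n^2\log\log n)$ triangles of the same area. In the plane, the upper bound $O(n^{7/3})$ of Pach and Sharir [15] was lowered in several steps to $O(n^{20/9})$ by Raz and Sharir [18]. In space, Erdős and Purdy obtained $O(n^{8/3})$, which was later improved as follows.

**Theorem 1.1** (Dumitrescu, Sharir and Tóth [9]). *Any $n$ points in $\mathbb R^3$ span $O(n^{17/7}\beta(n))$ unit-area triangles, where $\beta(n)=\exp(\alpha(n)^{O(1)})$ and $\alpha$ is the inverse Ackermann function.*

See [3] for related questions.

**Incidence tools.** We use two standard results.

**Theorem 1.2** (Szemerédi and Trotter [20]). *For $n$ points in $\mathbb R^3$ and $k\ge2$, there are $O(n^2/k^3+n/k)$ lines containing at least $k$ of the points.*

**Theorem 1.3** (Matoušek [14]). *For $2\le g<n$, any $n$ points in $\mathbb R^3$ can be split into classes of sizes between $g$ and $2g$, each enclosed in a relatively open simplex, so that every plane crosses (meets without containing) $O((n/g)^{2/3})$ of the simplices.*

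**Algebraic tools.** The next two results hold over any algebraically closed field $k$.

**Theorem 1.4** (Chardin [6]). *On an irreducible projective variety $V$ of dimension $q$, the forms of degree $T$ restrict to a space of dimension at most $\binom{T+q}{q}\deg V$.*

**Theorem 1.5** (Scheja and Storch [19]). *Let $B$ be the local algebra of $G_1,\dots,G_l\in k[X_1,\dots,X_l]$ at an isolated common zero. Write $G_i(X)-G_i(X')=\sum_j g_{ij}(X,X')(X_j-X'_j)$. Then the image of $\det(g_{ij})$ in $B\otimes B$ defines an isomorphism $\operatorname{Hom}_k(B,k)\to B$.*

We also use heights in function fields [2, Chapter 1]. For an irreducible variety $X$ with a given projective embedding, put
$$h_X(f_0:\dots:f_l)=-\sum_{\mathfrak v}\deg\mathfrak v\cdot\min_i\operatorname{ord}_{\mathfrak v}f_i ,\qquad h_X(f_1,\dots,f_l)=h_X(1:f_1:\dots:f_l),$$
where $\mathfrak v$ runs over the prime divisors of the normalization of the closure of $X$. Thus $h_X(f)$ is the degree of the zero divisor of $f\ne0$, and also of its polar divisor. Heights extend to finite extensions of $k(X)$. A polynomial map of degree $d$ multiplies heights by at most $d$, and the height of a root of a nonzero polynomial is at most that of its coefficient vector.

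Finally, by *transfer* we mean the Lefschetz principle. A first-order statement with algebraic parameters has the same truth value over $\mathbb C$, over $\overline{\mathbb Q}$, and, after reduction, over $\overline{\mathbb F}_p$ for all large $p$. This applies to statements about varieties of bounded degree.

**Cylinders and occupied rulings.** A *cylinder* of degree $d\ge2$ is the preimage of an irreducible plane curve of degree $d$ under a linear projection of 3-space onto the plane. The fibers that it contains are its *rulings*. Given a point set $P$, a ruling is *occupied* if it meets $P$. We regard a real circular cylinder as a complex cylinder of degree two.

**Our results.** In Section 2 we prove the bound $O(n^{7/3})$ for unit-area triangles in $\mathbb R^3$, with no assumption on the points. It rests on Theorem 3.1, proved in Section 3, which bounds the number of cylinders with at least $Cm^{1/3}$ occupied rulings by $O(m^2)$, where $m=|P|$.

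The proof lifts each cylinder to the curve of pairs (ruling, tangent plane), a spatial version of the lifting of Ellenberg, Solymosi and Zahl [10]. Two differential forms vanish on all these curves. After reduction modulo a large prime, each form yields an additional coordinate, and the extra dimensions make interpolation cheaper.

This step uses the $p$-derivations of Buium [4] and the formula for the differential of a Frobenius lift, familiar from [8]. Extracting algebraic information from lifts modulo $p^2$ goes back to Raynaud [17]. Our handling of multiplicities follows the zero estimates of Philippon [16] and the product theorem of Faltings [12]. Interpolation with multiplicities was also used recently, in a different way, in Lewko's proof of the Szemerédi–Trotter theorem over arbitrary fields [13].

Section 4 lists what remains open.

## 2 Unit-area triangles in space

**The setup.** For distinct $r_1,r_2\in\mathbb R^3$, the triangle $r_1r_2r$ has unit area exactly when $r$ lies on the cylinder with axis $r_1r_2$ and radius $2/|r_1r_2|$. As in [9], the line $r_1r_2$ is the *base line* of the triple $(r_1,r_2,r)$. The parallel line through $r$, which is a ruling of the cylinder, is its *top line*.

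**Theorem 2.1.** *Any $n$ points in $\mathbb R^3$ span $O(n^{7/3})$ triangles of unit area.*

### 2.1 Proof of Theorem 2.1

We need the following bounds, whose proof is deferred to Section 2.2.

**Lemma 2.2.**

*(a) For $m$ points and $n$ distinct circular cylinders in $\mathbb R^3$, the number of pairs (cylinder, occupied ruling of it) is $O(mn^{2/3}+m^{1/3}n)$.*

*(b) There are $O(m^{1/2}n^{5/6}+mn^{1/3}+n)$ incidences between $m$ points and $n$ distinct circles in the plane.*

Part (b) handles parallel cylinders. We need its exponent $4/3$ at $m=n$, so the planar bounds of Aronov and Sharir [1] and of Chan and Zheng [5], with exponents $15/11$ and $61/45$, do not suffice.

We count ordered triples $(r_1,r_2,r)$ of unit area. By Theorem 1.2, the lines with more than $n^{1/3}$ points have $O(n^{4/3})$ incidences in total. The points $r_1,r$ and the direction of the base line leave at most two choices for $r_2$. Hence $O(n^{7/3})$ triples have such a base line or top line.

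Now fix powers of two $k,l\le n^{1/3}$, with $k\ge 2$. Consider the triples whose base line has between $k$ and $2k-1$ points, and whose top line has between $l$ and $2l-1$ points. The set $E$ of ordered pairs on such base lines has size $O(n^2/k)$. A cylinder arises from at most $4k$ of these pairs, so $E$ splits into $4k$ groups, each giving distinct cylinders.

**The case $l\le k$.** Keep each point independently with probability $1/l$. Each relevant top line remains occupied with probability at least $1/2$. Apply Lemma 2.2(a) to the sample and to each group. By concavity, the number of triples is
$$O\Big(l\Big[\frac nl\,k^{1/3}|E|^{2/3}+\Big(\frac nl\Big)^{1/3}|E|\Big]\Big)=O\big(n^{7/3}(k^{-1/3}+l^{2/3}k^{-1})\big)=O(n^{7/3}k^{-1/3}).$$

**The case $l>k$.** For a direction $v$, let $L_v$ be the number of relevant top lines, and $e_v$ the number of pairs of $E$, with direction $v$. Then
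$$\sum_vL_v=O(n^2/l^3),\qquad \sum_ve_v=O(n^2/k),\qquad e_v\le2nk .$$
Projection along $v$ turns these top lines into points and these cylinders into circles. Applying Lemma 2.2(b) to each group bounds the number of triples by
$$O\Big(l\sum_v\big(k^{1/6}L_v^{1/2}e_v^{5/6}+k^{2/3}L_ve_v^{1/3}+e_v\big)\Big)=O\Big(\frac{n^{7/3}}{l^{1/2}}+\frac{n^{7/3}k}{l^2}+\frac{n^2l}{k}\Big).$$
Here we used $e_v^{1/3}\le(2nk)^{1/3}$ and the Cauchy–Schwarz inequality.

In both cases the sum over $k$ and $l$ is $O(n^{7/3})$. $\square$

### 2.2 Proof of Lemma 2.2

We use Theorem 3.1 below. To check its hypothesis, we show that an irreducible complex curve $\Gamma$, other than a line, lies on at most two real circular cylinders.

Such a cylinder meets the plane at infinity in two tangent lines of the conic $x^2+y^2+z^2=0$. Each of these lines has exactly one real point, the direction of the cylinder. A fixed point at infinity of $\Gamma$ lies on at most two tangents of the conic, which leaves at most two directions. The direction and $\Gamma$ determine the cylinder.

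Let $B$ be a large constant, let $B^{2/3}m^{1/3}\le k\le m$, and take a random subset of $m'=\lceil B(m/k)^{3/2}\rceil\le m$ points. Among $k$ given points on distinct rulings of a cylinder, the number sampled has mean $km'/m\ge B^{2/3}m'^{1/3}$, and its variance is at most its mean. So, with probability at least $1/2$, the cylinder meets the threshold of Theorem 3.1 for the sample.

Consequently $O((m/k)^3)$ cylinders have at least $k$ occupied rulings. The $i$-th richest cylinder therefore has $O(m^{1/3}+m/i^{1/3})$ of them, and summing over $i$ gives (a).

For parallel cylinders the same argument gives $O((m/k)^{3/2})$ in place of $O((m/k)^3)$. Hence the number of incidences between $m$ points and $n$ circles is
$$O(mn^{1/3}+m^{1/3}n).\tag{1}$$
This implies (b) when $n\le\max(m,2)$.

Otherwise we partition in dual space, as in [1]. Map the circle with center $(a,b)$ and radius $\varrho$ to $(a,b,\varrho^2-a^2-b^2)$, so that points become planes. Apply Theorem 1.3 with $g=\max(2,\lceil m^{3/2}n^{-1/2}\rceil)$.

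At most two of the planes contain any given simplex, since two circles share at most two points. This accounts for $2n$ incidences. If $m_i$ planes cross the $i$-th simplex, then $\sum m_i=O(m(n/g)^{2/3})=O(n)$. By (1) and concavity, the remaining incidences number
$$O\Big(\sum_i(m_ig^{1/3}+m_i^{1/3}g)\Big)=O(ng^{1/3})=O(n+m^{1/2}n^{5/6}).\qquad\square$$

## 3 Cylinders with many occupied rulings

**The setup.** We now allow complex cylinders of any bounded degree.

**Theorem 3.1.** *For every $e$ there is a constant $C$ with the following property. Let $P$ be a set of $m\ge1$ points in $\mathbb C^3$. Let $\mathcal C$ be a finite set of cylinders of degree at most $e$, each with at least $Cm^{1/3}$ occupied rulings. Assume that no irreducible curve, other than a line, lies on more than $2m^{2/3}$ of them. Then $|\mathcal C|=O_e(m^2)$. If the cylinders all have the same direction, then $|\mathcal C|=O_e(m)$.*

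### 3.1 Proof of Theorem 3.1

We introduce two liftings and state three lemmas about them. We then derive the theorem, and prove the lemmas in Sections 3.2–3.4. By transfer, we may assume that $P$ and $\mathcal C$ are defined over $\overline{\mathbb Q}$.

**Flags.** Let $M=\mathbb A^5$. A point $s=(a_0,a_1,b_0,b_1,u)$ of $M$, also written $(s_1,\dots,s_5)$, represents the line $y=a_0+a_1x,\ z=b_0+b_1x$ together with the plane
$$z-b_0-b_1x=u(y-a_0-a_1x).$$
Put
$$\theta_i=db_i-u\,da_i\qquad(i=0,1).$$
The *rank* $\rho(N)$ of an irreducible $N\subseteq M$ is the dimension of the span of $\theta_0|_N,\theta_1|_N$ over the function field of $N$. A curve of rank $0$ is *horizontal*.

For $r=(\lambda_0:\lambda_1:y:z)\in\mathbb P^3$, with $(\lambda_0,\lambda_1)\neq 0$, the flags whose line passes through $r$ form the 3-flat
$$F_r=\{\lambda_0a_0+\lambda_1a_1=y,\ \ \lambda_0b_0+\lambda_1b_1=z\}.$$
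We use this for affine points $r=(1:x:y:z)$ and for directions $r=(0:1:y:z)$.

The *lift* $\sigma^*\subset M$ of a cylinder $\sigma$ is the closure of the set of flags (nonsingular ruling, tangent plane along it). On $\sigma^*$ the coordinates $a_1,b_1$ are constant, $(a_0,b_0)$ traces a cross-section of $\sigma$, and $u=db_0/da_0$. So $\sigma^*$ is an irreducible horizontal curve of degree at most $e^2$, on which $u$ is not constant.

After a generic linear change of coordinates, the flags at all occupied nonsingular rulings of the cylinders of $\mathcal C$ belong to $M$. Let $S$ be the finite set of these flags. Each lift contains at least $Cm^{1/3}-e^2$ of them, and each of them lies in some $F_r$ with $r\in P$.

Let $N\subseteq M$ be irreducible of dimension $j$. Linear coordinates $(\xi_1,\dots,\xi_j,\eta_1,\dots,\eta_{5-j})$ on $M$ are *adapted* if $\xi$ is a separating transcendence basis of the function field of $N$. We call $N$ *$h$-tame* if $\deg N\le h$ and, in all adapted coordinates, the first and second partial derivatives of each $\eta_l$ with respect to $\xi$ have height at most $h$.

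**Lemma 3.2.** *Over $\mathbb C$, let $N\subseteq M$ be irreducible of dimension $j$ and contain the lifts of two distinct cylinders.*

*(i) We have $j\ge2$ and $\rho(N)\ge1$. If $\rho(N)=1$ then $j\le3$. If $\rho(N)=1$ and $j=3$, then for every affine point $r$, each one-dimensional component of $N\cap F_r$ is horizontal.*

*(ii) If $N$ is $h$-tame, then one of the following holds, with absolute implied constants.*

* *(A) The irreducible divisors of $N$ that lie in $F_r$ for some affine point $r$ have total degree $O(h)$.*
* *(B) There are irreducible divisors $E_i\subset N$ of total degree $O(h)$, each contained in $F_v$ for some direction $v$. The cylinders whose lifts lie in $N$ but in no $E_i$ all contain a common irreducible curve that is not a line.*

**Two more coordinates.** Let $p$ be a large prime and $\mathbb F=\overline{\mathbb F}_p$. Let $\mathcal O$ be the ring of Witt vectors of $\mathbb F$, that is, the ring of integers of the completed maximal unramified extension of $\mathbb Q_p$, and let $\phi$ be its Frobenius automorphism. A bar denotes reduction modulo $p$. The Fermat quotient of $a\in\mathcal O$ is
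$$\delta a=\frac{\phi(a)-a^p}{p}\bmod p .$$
To $s\in M(\mathcal O)$ we attach the point
$$\tilde s=(\bar s,w_0,w_1)\in\mathbb A^7_{\mathbb F},\qquad w_i=\delta b_i-\bar u^p\,\delta a_i .$$
On $R=\mathbb F[s_1,\dots,s_5,w_0,w_1]$ define five commuting derivations $D_1,\dots,D_5$, one for each coordinate of $M$:
$$D_{a_i}=\frac{\partial}{\partial a_i}+u^pa_i^{p-1}\frac{\partial}{\partial w_i},\qquad D_{b_i}=\frac{\partial}{\partial b_i}-b_i^{p-1}\frac{\partial}{\partial w_i},\qquad D_u=\frac{\partial}{\partial u}.$$

Give the $s_i$ weight $1$ and the $w_i$ weight $2p$. Let $R_T$ be the space of polynomials of weighted degree at most $2pT$. It is preserved by the $D_i$, and is spanned by products of $T$ elements of $R_1$. Degrees and heights on subvarieties of $\mathbb A^7$ always refer to the embedding given by $R_1$. On subvarieties of $M$ they have their ordinary meaning.

Let $V\subseteq\mathbb A^7$ be irreducible. Its *base* $N$ is the closure of its projection to $M$, and its *size* is
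$$\|V\|=\deg V/(2p)^{\dim N}.$$
We call $V$ *admissible* if, for every $\mathbb F$-derivation $\partial$ of $\mathbb F(N)$, the rule
$$\tilde\partial(G|_V)=\sum_i\partial(s_i)\,(D_iG)|_V\qquad(G\in R)\tag{2}$$
gives a well-defined derivation of $\mathbb F(V)$. Points, and $\mathbb A^7$ itself, are admissible and have size $1$.

**Lemma 3.3.**

*(a) Every irreducible $V$ with base $N$ has $\|V\|\ge\deg N$. If $V$ is admissible and $\|V\|<p$, then $\dim V\ge\dim N+\rho(N)$.*

*(b) Let $r$ be an affine point or a direction, with coordinates in $\mathcal O$, and let $W\subseteq F_{\bar r}$ be irreducible. There is an admissible variety $W^+$, of dimension $\dim W+1$ and size $\deg W$, that contains $\tilde s$ whenever $s\in F_r(\mathcal O)$ and $\bar s\in W$.*

*(c) Let $\gamma\subset M$ be an irreducible horizontal curve over $\overline{\mathbb Q}$. For all large $p$ there is an admissible curve $\tilde\gamma$, with base $\bar\gamma$ and size at most $\deg\gamma$, that contains $\tilde s$ for all $s\in S\cap\gamma$. It has a dense set of points of the form $\tilde s$ with $s\in\gamma(\mathcal O)$.*

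A *cover* of a family of varieties is a finite set of admissible varieties such that each member of the family lies in one of them.

**Lemma 3.4.** *There is an absolute integer constant $C_0$ with the following property. Let $t\ge1$ be an integer, let $\mathcal Z$ be a nonempty finite set of admissible varieties, put*
$$A=\sum_{Z\in\mathcal Z}\|Z\|\,t^{\dim Z},$$
*and assume that $p>C_0A$. Let $\mathcal Y$ be a finite family, each member $Y$ of which either belongs to $\mathcal Z$, or is an admissible curve with a one-dimensional base and at least $C_0t\|Y\|$ points in $\bigcup\mathcal Z$.*

*Then $\mathcal Y$ has a cover with $\sum_V\|V\|t^{\dim V}\le C_0A$, in which the base of each member $V$ is $C_0t\|V\|$-tame.*

**Choosing the parameters.** Let $K$ be a large integer depending only on $e$. Until the final count, implied constants are independent of $K$, $m$ and $p$. Put
$$t_q=K^{8-q}\lceil m^{1/3}\rceil\quad(1\le q\le8),\qquad\omega_q=t_1\cdots t_q,\qquad\omega_0=1 .$$
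Choose $C$, independent of $m$, so that $Cm^{1/3}-e^2\ge C_0e^2t_1$. Define $\operatorname{cost}(V)=\omega_{\dim V}\|V\|$. Since the $t_q$ decrease,
$$\omega_{q'}\le\omega_q\,t_q^{\,q'-q}\qquad(0\le q'\le7,\ 1\le q\le 7).\tag{3}$$

We only analyze varieties of cost at most $\omega_7$. Hence all sizes, degrees in $M$, tameness parameters and values of $A$ that occur below are at most some $\Delta=\Delta(m,e)$, independent of $p$.

For every $S'\subseteq S$ and $d\le\Delta$, fix an irreducible horizontal curve of degree $d$ through $S'$ over $\overline{\mathbb Q}$, if one exists. All the data now lie in one number field. Take $p>C_0\Delta$ large, and embed this field in $\mathcal O[1/p]$. By transfer, we may assume the following.

1. The data are integral at $p$. Reduction preserves distinctness of flags, cylinders and directions, the formation of lifts, the relations $s\notin F_r$ for $s\in S$ and $r\in P$, and the hypothesis on common curves.
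2. Lemma 3.2 holds over $\mathbb F$ for cylinders of degree at most $e$, when $\deg N$ and $h$ are at most $\Delta$.
3. Lemma 3.3(c) applies to the lifts $\sigma^*$ and to the curves just fixed. If the reduction of $S'\subseteq S$ lies on an irreducible horizontal curve of degree $d\le\Delta$, then $S'$ lies on such a curve over $\overline{\mathbb Q}$.

Write $\tilde\sigma$ for the admissible curve obtained from $\sigma^*$. Its cost is between $t_1$ and $e^2t_1$.

**A cheapest cover.** Take a cover of $\{\tilde\sigma:\sigma\in\mathcal C\}$ of minimum total cost. It exists because costs are positive multiples of $(2p)^{-5}$. Its cost is at most $\operatorname{cost}(\mathbb A^7)=\omega_7$. We claim that it consists of the curves $\tilde\sigma$ themselves.

Suppose that it has a member $V$ of dimension $q\ge2$, with base $N$ of dimension $j$. Then $V$ contains at least two of the curves, since a single curve costs less than $V$. Lemmas 3.2(i) and 3.3(a) give $q\ge j+1\ge3$.

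We first show that $N$ is tame. Apply Lemma 3.4 with $\mathcal Z=\mathcal Y=\{V\}$ and $t=2C_0t_{q+1}$. It gives an admissible $V'\supseteq V$, of some dimension $q'$, with $\|V'\|t^{q'}\le C_0\|V\|t^q$. If $q'>q$, then
$$\operatorname{cost}(V')\le\omega_q\,t_{q+1}^{\,q'-q}\|V'\|\le\tfrac12\operatorname{cost}(V),$$
contrary to minimality. So $V'=V$, and $N$ is $h$-tame with $h=O(t_{q+1}\|V\|)$.

In each case of Lemma 3.2(ii), we now cover the curves $\tilde\sigma\subset V$ at cost $O(\operatorname{cost}(V)/K)$. For large $K$ this is a contradiction.

*Case (B).* The cylinders of $\mathcal C$ whose reduced lifts lie in $E_i$ have a common direction. By Lemma 3.3(b,c), their curves $\tilde\sigma$ lie in $E_i^+$. The varieties $E_i^+$ have dimension $j\le q-1$, and total cost $O(\omega_{q-1}h)=O(\operatorname{cost}(V)/K)$.

At most $2m^{2/3}$ cylinders remain. Covering them by their own curves costs $O(m^{2/3}t_1)=O(\omega_3/K)$.

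*Case (A).* For $r\in P$, the components of $N\cap F_{\bar r}$ have total degree at most $\deg N\le\|V\|$. They have dimension $j-1$ or $j-2$, because an affine point lies on only one ruling of a cylinder, so $N\not\subseteq F_{\bar r}$.

For each such component $W$ we put into $\mathcal Z$ one admissible variety, of size at most $\deg W$, that contains $\tilde s$ for all $s\in S$ with $\bar s\in W$.

* If $\dim W=j-1$, take $W^+$, of dimension at most $q-1$. Each divisor is used only once, so these varieties have total size $O(h)$.
* If $\dim W=j-2$ and $q=j+2$, take $W^+$.
* If $\dim W=j-2$ and $q=j+1$, then $\rho(N)=1$ and $j\le3$. For $j=2$, the point $W$ is the reduction of at most one $s\in S$, and we take $\tilde s$ if there is one. For $j=3$, the curve $W$ is horizontal, and condition 3 supplies an admissible curve.

In the last two items the chosen varieties have dimension $q-3$, and their total size is at most $m\|V\|$. With $t=t_q$ we therefore have
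$$A=O\big(h\,t_q^{\,q-1}+m\|V\|t_q^{\,q-3}\big)=O\big(\|V\|t_q^{\,q}/K\big).$$
Each $\tilde\sigma\subset V$ has at least $C_0e^2t_1$ points in $\bigcup\mathcal Z$. By Lemma 3.4 and (3), these curves have a cover of cost at most $C_0A\,\omega_qt_q^{-q}=O(\operatorname{cost}(V)/K)$. This proves the claim.

It follows that $|\mathcal C|\,t_1\le\omega_7$, so $|\mathcal C|=O_e(m^2)$. If all the cylinders have direction $v$, then $F_{\bar v}^{\,+}$ alone is a cover, of cost $\omega_4$, and so $|\mathcal C|=O_e(m)$. This proves the theorem, subject to the three lemmas. $\square$

### 3.2 Proof of Lemma 3.2

**Part (i).** Put $\alpha_i=b_i-ua_i$, so that $\theta_i=d\alpha_i+a_i\,du$. The point $\psi(s)=(u,\alpha_0,\alpha_1)$ represents the plane of the flag $s$. We view $s$ as the point $\psi(s)\in\mathbb A^3$ together with the vector $\nu(s)=(1,-a_0,-a_1)$, which spans the common kernel of $\theta_0$ and $\theta_1$.

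In these terms, for $r=(x,y,z)$, the flat $F_r$ consists of the pairs with $\psi(s)$ in the plane $\Pi_r=\{uy+\alpha_0+\alpha_1x=z\}$ and $\nu(s)$ parallel to it.

The curve $\psi(\sigma^*)$ determines $\sigma$, since $a_i=-d\alpha_i/du$ along it. So the closure $G$ of $\psi(N)$ has dimension at least $2$. On the other hand, $\dim G\le\rho(N)+1$, because $du,d\alpha_0,d\alpha_1$ lie in the span of $du,\theta_0,\theta_1$. Thus $j\ge2$ and $\rho(N)\ge1$.

Suppose that $\rho(N)=1$. Then $G$ is a surface, on which $u$ is not constant. For generic $s\in N$ the forms $\theta_0,\theta_1$ are dependent on the tangent plane of $G$ at $\psi(s)$, so that plane contains $\nu(s)$. Hence $N$ lies in the irreducible threefold of tangent directions of $G$. This gives $j\le3$, with equality only if $N$ is that threefold.

Let $j=3$, and let $W$ be a one-dimensional component of $N\cap F_r$. If $\psi(W)$ is a point, $W$ is horizontal. Otherwise $\psi(W)$ is dense in a curve $\gamma\subseteq G\cap\Pi_r$.

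For generic $s\in W$, the vector $\nu(s)$ lies in a limit $T$ of tangent planes of $G$ at smooth points tending to $\psi(s)$. Whitney's condition (a) holds at all but finitely many points of $\gamma$ [21], so $T$ also contains the tangent line of $\gamma$.

If $T$ is parallel to $\Pi_r$, then every pair $(\psi(s),\nu)\in M$ with $\nu\parallel\Pi_r$ lies in $N\cap F_r$. If this happened for infinitely many $s$, then $N\cap F_r$ would contain a surface containing $W$, which is impossible. So for generic $s$ the planes $T$ and $\Pi_r$ share just one direction. Thus $\nu(s)$ is tangent to $\gamma$, and $W$ is horizontal.

**Part (ii).** Choose adapted coordinates for which $\xi:N\to\mathbb A^j$ is finite. All derivatives below are with respect to $\xi$. Put
$$\Phi(s,\tau)=(\tau,\ a_0+a_1\tau,\ b_0+b_1\tau).$$
The closure of $\Phi(N\times\mathbb A^1)$ is irreducible and contains two cylinders, so it is three-dimensional. Hence $(da_0+\tau\,da_1)\wedge(db_0+\tau\,db_1)$ does not vanish identically on $N$. Let $J(\tau)\in\mathbb C(N)[\tau]$ be a nonzero coefficient of this form. It has degree at most two in $\tau$.

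Let $L$ be the splitting field of $J$. For each root $\tau$, put $\Phi_\tau=\Phi(s,\tau)\in L^3$. By tameness and implicit differentiation, the coefficients of $J$, its roots, and the first derivatives of the $\Phi_\tau$ all have height $O(h)$.

*Suppose that the image of some $\Phi_\tau$ has closure $\Gamma$ of dimension at most one.* Let $N'\subset N\times\mathbb P^1$ be the closure of the graph of the algebraic function $\tau$. It surjects onto $N$, and $\Phi$ extends to a morphism from $N'$ to the projective closure of $\Gamma$.

The components of $N'\cap\{\tau=\infty\}$ project isomorphically to divisors $E_i$ of $N$. These lie under poles of $\tau$, so their total degree is $O(h)$. Each component is mapped to one of the finitely many points $v$ at infinity of $\Gamma$, so $E_i\subseteq F_v$.

Let $\sigma^*\subset N$ lie in no $E_i$, and choose a curve in $N'$ dominating $\sigma^*$. On it $\tau$ is generically finite. Its image in $\Gamma$ therefore consists of points on infinitely many rulings of $\sigma$. So $\Gamma$ is a curve on $\sigma$, and it is not a line, since $\sigma$ is not a plane. This is (B).

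*Suppose instead that each $\Phi_\tau$ has a nonzero $2\times2$ Jacobian minor*, and fix one for each root. Call a prime divisor $\mathfrak v$ of the normalization of $N$ in $L$ *exceptional* if it is either

* a pole of a first derivative of some $a_i$, $b_i$ or $\Phi_\tau$; or
* a zero of the leading coefficient of $J$, or of one of the fixed minors.

The divisors of $N$ lying under exceptional $\mathfrak v$ have total degree $O(h)$.

We use the following fact. *If $f,g\in L$ vanish at $\mathfrak v$ and their first derivatives are regular there, then their $2\times2$ Jacobian minors vanish at $\mathfrak v$.* Indeed, let $H(\xi)=0$ be the irreducible equation of the image of $\mathfrak v$. The vector fields $H_{\xi_i}\partial_{\xi_l}-H_{\xi_l}\partial_{\xi_i}$ annihilate $H$. The completion at $\mathfrak v$ lies in a field obtained from the completion at $H$ by an unramified extension and a root of $H$, so these vector fields preserve the maximal ideal of $\mathfrak v$. Hence, modulo $\mathfrak v$, both $\nabla f$ and $\nabla g$ are multiples of $\nabla H\ne0$.

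Now let $W\subseteq F_r$ be a divisor of $N$, with $r=(x,y,z)$, and suppose that a non-exceptional $\mathfrak v$ lies over it. Applied to $a_0+xa_1-y$ and $b_0+xb_1-z$, the fact shows that $J(x)$ vanishes at $\mathfrak v$. The leading coefficient of $J$ is a unit there, so $J$ has a root $\tau\equiv x\pmod{\mathfrak v}$.

Then $\Phi_\tau-r$ vanishes at $\mathfrak v$. By the fact again, so does the fixed minor of $\Phi_\tau$, a contradiction. This gives (A). $\square$

### 3.3 Proof of Lemma 3.3

**Part (a).** Let $j=\dim N$ and $q=\dim V$. Choose $q-j$ of the $w_i$ that form a transcendence basis of $\mathbb F(V)$ over $\mathbb F(N)$, and let $d$ be the degree of the remaining finite extension. Together with $j$ generic polynomials of degree $2p$ in $s$, they define a map $V\to\mathbb A^q$ of degree $(2p)^jd\deg N$. This map is a linear projection in the embedding by $R_1$. Hence $\|V\|\ge d\deg N$.

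If $\|V\|<p$, the finite extension is separable. The derivations of $\mathbb F(V)$ that vanish on $\mathbb F(N)$ then form a space of dimension $q-j$.

Let $V$ be admissible, and let $\partial$ be a derivation of $\mathbb F(N)$. In characteristic $p$ the $p$-th power of a derivation is a derivation, so $(\tilde\partial)^p-\widetilde{\partial^p}$ belongs to this space. By (2),
$$\tilde\partial w_i=u^pa_i^{p-1}\partial a_i-b_i^{p-1}\partial b_i .$$
Hochschild's identity $\partial^{p-1}(f^{p-1}\partial f)=f^{p-1}\partial^pf-(\partial f)^p$ now gives
$$\big((\tilde\partial)^p-\widetilde{\partial^p}\big)w_i=(\partial b_i-u\,\partial a_i)^p=\theta_i(\partial)^p .$$
As $\partial$ varies, these derivations span a space of dimension $\rho(N)$. So $q-j\ge\rho(N)$.

**The chain rule for $\delta$.** Let $\tau_1,\dots,\tau_l$ be étale coordinates on a smooth affine $\mathcal O$-scheme. Extend $\phi$ to the $p$-adic completion of its coordinate ring by $\phi(\tau_i)=\tau_i^p$, and put $f_\delta=(\phi(f)-f^p)/p\bmod p$. Taylor expansion modulo $p^2$ at an $\mathcal O$-point $s$, and differentiation of the definition, give
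$$\delta(f(s))=f_\delta(\bar s)+\sum_i f_{\tau_i}(\bar s)^p\,\delta(\tau_i(s)),\qquad df_\delta=\sum_i (f_{\tau_i})^{p}\tau_i^{p-1}d\tau_i-f^{p-1}df .\tag{4}$$

**Part (b).** Let $f=\lambda_0a_0+\lambda_1a_1-y$ and $g=\lambda_0b_0+\lambda_1b_1-z$ be the equations of $F_r$. By (4), the polynomial
$$\Psi=\lambda_0^pw_0+\lambda_1^pw_1+g_\delta-u^pf_\delta\in R_1$$
vanishes at $\tilde s$ for every $s\in F_r(\mathcal O)$. Moreover,
$$D_{a_i}\Psi=\lambda_iu^pf^{p-1},\qquad D_{b_i}\Psi=-\lambda_ig^{p-1},\qquad D_u\Psi=0 ,$$
and all of these vanish over $W$. Hence $W^+=(W\times\mathbb A^2)\cap\{\Psi=0\}$ is admissible.

The equation $\Psi=0$ eliminates one of the $w_i$. So $W^+\cong W\times\mathbb A^1$ is embedded by $R_1$ as a cone over the degree-$2p$ Veronese image of $W$. Its size is therefore $\deg W$.

**Part (c).** For large $p$, the smooth projective model of $\gamma$ has good reduction $X$, birational to $\bar\gamma$. We may also assume that its points at infinity and its points over $S$ are $\mathcal O$-points with distinct reductions.

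Let $\tau$ be a local étale coordinate on the affine part of the model. Horizontality says that $db_i/d\tau=u\,da_i/d\tau$. So the terms with $\delta\tau$ in (4) cancel, and the last two coordinates of $\tilde s$ are the values at $\bar s$ of the regular functions
$$w_i=(b_i)_\delta-u^p(a_i)_\delta .$$
These functions do not depend on $\tau$, since every point of $X$ lifts to an $\mathcal O$-point. Let $\tilde\gamma$ be the closure of the image of $(s,w_0,w_1)$. The second formula in (4) gives $dw_i=u^pa_i^{p-1}da_i-b_i^{p-1}db_i$, so $\tilde\gamma$ is admissible.

At a point at infinity, let $l$ be the largest pole order of the $s_i$, and choose $\tau$ vanishing along the corresponding $\mathcal O$-point. Since $(\tau^{-l}f)_\delta=\tau^{-lp}f_\delta$, the $w_i$ have poles of order at most $2pl$ there. So does every element of $R_1$. The numbers $l$ add up to $\deg\gamma$, whence $\deg\tilde\gamma\le2p\deg\gamma$. $\square$

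### 3.4 Proof of Lemma 3.4

All implied constants in this proof are absolute. Say that $G\in R$ has *order at least $l$* along a variety if $D^\alpha G$ vanishes on it for all $|\alpha|<l$. Put $\mu=\lfloor p/10\rfloor$.

**Step 1: Counting conditions from above.** Let $T\le7^8t$. We show that the polynomials of order at least $9\mu$ along all members of $\mathcal Y$ have codimension $O(p^5A)$ in $R_T$.

Let $Z$ be admissible, with a base of dimension $j$, and take adapted coordinates. Write $D_\xi,D_\eta$ for the corresponding constant linear combinations of the $D_i$. By (2), whenever $G$ vanishes on $Z$, the $D_{\xi_i}G$ are linear combinations of the $D_{\eta_l}G$ on $Z$. Induction on the total order, and then on the number of $\xi$-derivatives, gives
$$G\text{ has order at least }l\text{ along }Z\iff (D_\eta^\beta G)|_Z=0\ \text{ for all }|\beta|<l.\tag{5}$$
By Theorem 1.4, order $10\mu$ along $Z$ thus imposes
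$$O(p^{5-j}\deg Z\cdot t^{\dim Z})=O(p^5\|Z\|t^{\dim Z})$$
linear conditions on $R_T$.

Suppose that $G$ satisfies these conditions for all $Z\in\mathcal Z$. Let $Y\in\mathcal Y\setminus\mathcal Z$ and $|\alpha|<9\mu$. On the normalization of $Y$, formula (2) shows that $D^\alpha G$ and its first $\mu-1$ derivatives vanish over each point of $Y\cap\bigcup\mathcal Z$. As $\mu<p$, this gives at least $C_0t\|Y\|\mu$ zeros, counted with multiplicity. That exceeds $T\deg Y=2pT\|Y\|$, so $D^\alpha G$ vanishes on $Y$, as required.

**Step 2: Counting conditions from below.** This step is a weighted version of an estimate of Chardin and Philippon [7].

For an irreducible $V$, let $c(V)$ be the rank of $D_1,\dots,D_5$ modulo the tangent space of $V$ at a generic point. A combination of the $D_i$ that is tangent to $V$ projects to a tangent vector of the base $N$. Hence $c(V)\ge5-\dim N$, with equality exactly when $V$ is admissible.

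Let $I\subseteq R_T$ be a subspace. Let $\mathcal V$ be a set of $q$-dimensional irreducible components of its zero set, along which all members of $I$ have order at least $\mu$. We claim that the polynomials of order at least $\mu$ along all $V\in\mathcal V$ have codimension
$$\Omega\Big(\sum_{V\in\mathcal V}\mu^{c(V)}T^q\deg V\Big)\quad\text{in }R_{7T}.\tag{6}$$

Take $7-q$ generic members of $I$ and $q$ generic members $H_1,\dots,H_q$ of $R_T$. By Bertini's theorem, the $H_i$ cut each $V$ transversally in $T^q\deg V$ general points $z$. These points are isolated zeros of the seven polynomials. Let $B_z$ be their local algebras.

The determinant of Theorem 1.5 lies in $R_{7T}\otimes R$. Its image in $B_z\otimes B_{z'}$ is zero for $z\ne z'$: by Cramer's rule it is annihilated by every $X_i-X_i'$, and one of these is a unit. Theorem 1.5 therefore shows that the map $R_{7T}\to\bigoplus_zB_z$ is onto.

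At such a point $z\in V$, choose $c=c(V)$ of the $D_i$ that are independent modulo $T_zV$. Using only these, define the ring homomorphism
$$G\longmapsto\sum_{|\alpha|<\mu}(D^\alpha G)|_V\,\frac{\varepsilon^\alpha}{\alpha!}\ \in\ \widehat{\mathcal O}_{V,z}[\varepsilon_1,\dots,\varepsilon_c]/(\varepsilon)^\mu ,$$
where $\widehat{\mathcal O}_{V,z}$ is the completed local ring. It is onto on cotangent spaces, and hence onto after completing $R$ at $z$. It kills all polynomials of order at least $\mu$ along $V$, including $I$.

The images of the $H_i$, together with the $\varepsilon_i$, are formal coordinates. Dividing by the former yields a quotient $\mathbb F[\varepsilon]/(\varepsilon)^\mu$ of $B_z$, of dimension at least $\mu^c/c!$. Summing over $z$ proves (6).

**Step 3: The cover.** For $0\le i\le8$ put $T_i=7^{8-i}t$. Let $I_i\subseteq R_{T_i}$ consist of the polynomials of order at least $(i+1)\mu$ along all members of $\mathcal Y$. The zero sets $X_i$ of the $I_i$ increase with $i$, and contain every $Y\in\mathcal Y$.

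For a fixed $Y$, the largest dimension of a component of $X_i$ containing $Y$ cannot increase eight times. So for some $i\le7$, the variety $Y$ lies in a common component of $X_i$ and $X_{i+1}$. Let $\mathcal V_i$ be the set of these common components.

Let $I_i'\subseteq R_{T_i}$ consist of the polynomials of order at least $(i+2)\mu$ along all members of $\mathcal Y$. Their derivatives of order at most $\mu$ belong to $I_i$. Hence they have order at least $\mu$ along every $V\in\mathcal V_i$.

Since $I_{i+1}\subseteq I_i'$, Step 2 applies with $I=I_{i+1}$, for each dimension $q$ separately. Comparing (6) with the bound of Step 1 on the codimension of $I_i'$ gives
$$\sum_{V\in\mathcal V_i}p^{\,c(V)+j(V)-5}\,\|V\|\,t^{\dim V}=O(A),$$
where $j(V)$ is the dimension of the base.

As $\|V\|\ge1$ and $p>C_0A$, every exponent $c(V)+j(V)-5$ is zero. So all these varieties are admissible, and $\bigcup_i\mathcal V_i$ is a cover with the required sum.

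**Step 4: Tameness.** Fix $V\in\mathcal V_i$, with base $N$ of dimension $j$. Put $c=5-j$, $T=T_i$ and $L=\mathbb F(V)$. Since $\deg N\le\|V\|$, we may assume that $1\le j\le4$. Fix any adapted coordinates.

Let $Q_l\subseteq R_T$ be the space of polynomials of order at least $l$ along $V$. To $G\in Q_l$ attach the form
$$G_{(l)}(\zeta)=\sum_{|\beta|=l}(D_\eta^\beta G)|_V\,\frac{\zeta^\beta}{\beta!}\in L[\zeta_1,\dots,\zeta_c].$$
Let $U_l$ be the $L$-span of these forms. By (5), $G_{(l)}=0$ exactly when $G\in Q_{l+1}$. An element of $U_l$ is determined by a suitable set of $\dim_LU_l$ of its coefficients, so
$$\dim_{\mathbb F}(Q_l/Q_{l+1})\le\dim_LU_l\cdot\dim_{\mathbb F}(R_T|_V).$$

Now (6), applied to $V$ alone, and Theorem 1.4 give $\sum_{l<\mu}\dim U_l=\Omega(\mu^c)$. Each term is at most $\mu^{c-1}$. Hence, for an absolute constant $\kappa>0$, some $l$ with $\kappa\mu\le l<\mu$ has $\dim U_l\ge\kappa\mu^{c-1}$. Put $d=\lfloor\kappa\mu/2\rfloor$.

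*The forms $G_{(d)}$, for $G\in Q_d$, have no common nontrivial zero over $\overline L$.* Indeed, they include the partial derivatives of order $l-d$ of all the forms $G_{(l)}$. Suppose that these vanish at $(1,0,\dots,0)$, after a linear change of $\zeta$. Since $l<p$, no form in $U_l$ then has a monomial divisible by $\zeta_1^d$. So $\dim U_l\le d\mu^{c-2}<\kappa\mu^{c-1}$, a contradiction.

We may therefore choose $G^1,\dots,G^c\in Q_d$ whose forms have no common nontrivial zero.

Let $v\in L^c$, and let $H$ be the joint height on $V$ of the coefficients of the $c$ polynomials $G^k_{(d)}(\zeta-v)$. The resultant of their homogenizations and of a variable linear form $\lambda_0\zeta_0+\dots+\lambda_c\zeta_c$ is a nonzero multiple of
$$(\lambda_0+\lambda_1v_1+\dots+\lambda_cv_c)^{d^c}.$$
It has degree $d^{c-1}$ in the coefficients of each polynomial. Comparing heights, we get
$$h_V(v)\le cH/d.\tag{7}$$

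Let $\varphi=\varphi_1+\varphi_2+\cdots$ be the Taylor expansion of the increment of $\eta$ on $N$, as a function of the increment $\varepsilon$ of $\xi$. Here $\varphi_k$ is homogeneous of degree $k$, with coefficients in $\mathbb F(N)$. Put
$$G^\natural(\varepsilon,\zeta)=\sum_{\alpha,\beta}(D_\xi^\alpha D_\eta^\beta G)|_V\,\frac{\varepsilon^\alpha\zeta^\beta}{\alpha!\,\beta!}.$$
All series are taken modulo terms of total degree $p$.

By (2) and the chain rule, $G^\natural(\varepsilon,\varphi(\varepsilon))$ is the Taylor series of $G|_V$ with respect to the derivations $\tilde\partial_{\xi_i}$. So it is zero when $G|_V=0$. Apply this to $D_\eta^\beta G$, for $G\in Q_d$ and $|\beta|<d$. It follows that every term of $G^\natural(\varepsilon,\varphi(\varepsilon)+\zeta)$ has degree at least $d$ in $\zeta$, and that its part of total degree $d$ is $G_{(d)}(\zeta)$.

Since $2d<p$, for a constant vector $a\in\mathbb F^j$ and a variable $\tau$ we obtain
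$$G_{(d)}(\zeta-\varphi_1(a))=[\tau^d]\;G^\natural(\tau a,\tau\zeta),\qquad G_{(d)}(\zeta-\varphi_2(a))=[\tau^{2d}]\;G^\natural\big(\tau a,\ \tau\varphi_1(a)+\tau^2\zeta\big),$$
where brackets denote coefficient extraction.

The coefficients of the first polynomial lie in $R_T|_V$, so their joint height is at most $T\deg V$. By (7), $h_V(\varphi_1(a))\le cT\deg V/d$. The coefficients of the second then have joint height at most
$$T\deg V+2d\,h_V(\varphi_1(a))=O(T\deg V).$$
Using (7) again, both $\varphi_1(a)$ and $\varphi_2(a)$ have height $O(t\deg V/p)$ on $V$.

Finally, $h_V(f)\ge(2p)^{j-1}h_N(f)$ for every $f\in\mathbb F(N)$. To see this, note that each component $E$ of a generic level set of $f$ on $N$ is dominated by a component of the level set on $V$, of at least the same multiplicity. By Lemma 3.3(a), that component has degree at least $(2p)^{j-1}\deg E$.

So $\varphi_1(a)$ and $\varphi_2(a)$ have height $O(t\|V\|)$ on $N$, for every $a$. By polarization, the same holds for all first and second derivatives of $\eta$. Thus $N$ is $O(t\|V\|)$-tame. This completes the proof of Lemma 3.4, and with it the proofs of Theorems 3.1 and 2.1. $\square$

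## 4 Conclusion

Theorem 2.1 lowers the exponent for unit-area triangles in space from $17/7$ to $7/3$. It does not determine the true order of growth, for which the lattice gives only $\Omega(n^2\log\log n)$.

The exponents $1/3$ and $2$ in Theorem 3.1 are attained together by parabolic cylinders. Take the grid $[k]\times[k]\times[19k^4]$, which has $m=19k^6$ points, and the surfaces
$$z=a+bx+cy+(ux+vy)^2,\qquad a\in[k^4],\quad b,c\in[k^3],\quad k<u,v\le2k,\quad\gcd(u,v)=1 .$$
These are $\Theta(m^2)$ cylinders, each with $k^2=\Theta(m^{1/3})$ occupied rulings. So a smaller exponent for triangles would have to exploit circularity more strongly, or use the fact that the axes are spanned by the same points.

It would be interesting to extend Theorem 3.1 to all developable surfaces of bounded degree, whose lifts are also horizontal curves, and to treat unit-area triangles in $\mathbb R^4$ and $\mathbb R^5$. We also do not know a proof of Theorem 3.1 that stays in characteristic zero.
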